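\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\Op}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Blowup for defocusing NLS below the energy space]
{Finite time blowup for a class of defocusing nonlinear Schr\"odinger systems below the energy space}
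\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35B44}
\keywords{Nonlinear Schr\"odinger system, low regularity, blowup}

\begin{abstract}
We show that global well-posedness can fail for the defocusing, energy-subcritical Schr\"odinger system
$$
iu_t+\Delta u=\nabla G(u),\qquad u(0)\in H^s(\R^n;\C^m),
$$
with $s$ strictly above the scaling regularity $s_c=\frac n2-\frac2p$. For every $n\ge3$ and $\frac4n<p<\frac4{n-2}$ we construct a strictly positive, phase invariant potential $G$, homogeneous of degree $p+2$, and a solution with data in $H^s$, $s>s_c$, that blows up in finite time. The potential may be given any finite degree of smoothness away from the origin. These systems have the symmetries, conservation laws, and Morawetz inequalities of the scalar power-type equation, so no argument based on these properties alone can lower the known regularity thresholds to $s_c$. The scalar problem itself remains open.
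\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{equation}
\begin{cases}
iu_t+\Delta u=F(u),\qquad F:=\nabla G,\\
u(0,x)=u_0(x)\in H^s(\R^n),
\end{cases}
\end{equation}
for a function $u$ with values in $\C^m=\R^{2m}$. Throughout, $n\ge3$ and $\frac4n<p<\frac4{n-2}$. We call $G:\C^m\to\R$ a \emph{defocusing potential of class $C^k$}, $k\ge3$, if it is $C^k$ and strictly positive on $\C^m\setminus\{0\}$ and
\begin{equation}\label{homog}
G(\zeta Z)=|\zeta|^{p+2}G(Z)\qquad\text{for all }\zeta\in\C,\ Z\in\C^m.
\end{equation}
When $m=1$, this forces $F(u)$ to be a positive multiple of $|u|^pu$. For every $m$ we have $G(Z)\sim|Z|^{p+2}$, $|F'(Z)|\lesssim|Z|^p$, and
\begin{equation}\label{holder}
|F'(Z)-F'(W)|\lesssim|Z-W|^{\min\{1,p\}}(|Z|+|W|)^{p-\min\{1,p\}}.
\end{equation}

The flow conserves the mass $\|u(t)\|_2^2$ and the energy
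$$
E(u(t)):=\int_{\R^n}\bigl[\tfrac12|\nabla u|^2+G(u)\bigr]\,dx.
$$
It commutes with translations, phase rotations, Galilean boosts, and the scaling $u\mapsto v^{2/p}u(v^2t,vx)$. The scaling singles out the regularity $s_c:=\frac n2-\frac2p\in(0,1)$. The virial, Morawetz, and interaction Morawetz inequalities hold as for $m=1$, since they follow from the local conservation laws and the sign of $G$.

The theory of Cazenave and Weissler \cite{CW} gives local solutions for $s\ge s_c$, and the conservation laws make them global for $s=1$. In the scalar case, solutions are expected to be global and to scatter for every $s\ge s_c$. For the cubic equation on $\R^3$, Bourgain \cite{B} proved global existence for $s>\frac{11}{13}$, and Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT} proved scattering for $s>\frac45$. Dodson \cite{D} reached all $s>s_c$ for radial data, and Su and Zhao \cite{SZ} recently removed the symmetry assumption. Wang \cite{W} obtained the analogous theorem for algebraic nonlinearities on $\R^2$. For results at $s=s_c$ under an a priori bound on the critical norm, see \cite{KM,Mu}.

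Less is known for general $p$. Visan and Zhang \cite{VZ} proved scattering for $s>s_0(n,p)$, with an explicit threshold $s_0\in(s_c,1)$. Ma, Miao, Song, and Zheng \cite{MMSZ} lowered the threshold, which still exceeds $s_c$. The method of \cite{VZ} is insensitive to the form of the nonlinearity: it rests on pointwise bounds such as \eqref{holder}, on the conservation laws, and on the interaction Morawetz inequality. It is natural to ask whether the gap between $s_c$ and $s_0$ comes only from losses in the estimates.

We show that, for defocusing potentials in general, the gap cannot be closed.

\begin{theorem}\label{main}
Let $n\ge3$, $\frac4n<p<\frac4{n-2}$, and $k\ge3$. There exist $m\ge1$, a defocusing potential $G:\C^m\to\R$ of class $C^k$, a regularity $s_*\in(s_c,1)$, and $u_0\in H^{s_*}(\R^n)$ for which the solution to \eqref{equation} blows up at a finite time $T$. More precisely,
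$$
u\in C([0,T);H^{s_*}_x)\cap C^{k+2}([0,T)\times\R^n),
$$
and for some $c>0$,
$$
\|u(t)\|_{\dot H^{s_c}_x}\gtrsim\|u(t)\|_{L^{np/2}_x}\gtrsim(T-t)^{-c}.
$$
In particular, \eqref{equation} is not globally wellposed in $H^s_x$ for any $s_c\le s\le s_*$.
\end{theorem}

The table compares Theorem~\ref{main} with the positive results.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}
\hline nonlinearity & regularity & conclusion\\
\hline $|u|^pu$, $n\ge3$ & $s>s_0(n,p)>s_c$ & scattering \cite{VZ,MMSZ}\\
\hline $|u|^2u$, $n=3$ & $s>s_c$ & scattering \cite{SZ}\\
\hline a defocusing $\nabla G(u)$, $n\ge3$ & $s_c\le s\le s_*$ & blowup\\
\hline
\end{tabular}
\end{center}

\begin{remarks}\ \\
1. The theorem does not decide the scalar problem, and it does not produce a $C^\infty$ potential. The dimension $m$ is large, the gap $s_*-s_c$ is small, and both depend on $n$, $p$, and $k$. What it shows about the scalar equation is that a proof reaching $s_c$ must use a property of $|u|^pu$ that general defocusing potentials lack.

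\noindent
2. The data necessarily has infinite energy. Approximating it by Schwartz functions, we see that for $s_c<s\le s_*$ the global $H^1_x$ solutions obey no bound of the form $\sup_{[0,T]}\|u(t)\|_{H^s_x}\le C(\|u_0\|_{H^s_x})$.
\end{remarks}

The closest earlier work is that of Tao \cite{T}, who constructed blowup for energy-\emph{supercritical} defocusing systems with a smooth forcing term. We take from him the order of the construction: first choose densities that obey the conservation laws, then find a field with these densities by Nash's embedding theorem \cite{N}, and choose the potential last. Tao's solution is discretely self-similar, which energy conservation forbids in our range of $p$. Our solution instead collapses in a hydrodynamic regime, as do the supercritical scalar solutions of Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS}. Its densities play the role of a subsolution in the sense of De Lellis and Sz\'ekelyhidi \cite{DS}.

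The main new issue is the supply of energy. Our solution has the form $(U,w)$, where $U$ collapses and its energy tends to infinity. The energy is delivered by $w$, a superposition of incoming linear waves that belongs to $H^{s_*}_x$. To be this small, the waves must have frequency far above the natural frequency $|U|^{p/2}$. As $G$ is $C^k$, one encounter with such a wave can change the energy of $U$ only by a tiny fraction. Many encounters are therefore needed, although the Morawetz inequality forbids $U$ to stay concentrated.

We make $U$ refocus the same energy repeatedly. Each concentration event contains $b$ successive smaller events, and each of these borrows a fraction $1/A$ of its energy. The key point, Lemma~\ref{block}, is that $A$ does not depend on $b$. After $J$ generations there are $b^J$ opportunities for absorption, at the cost of a factor of only $A^{-J}$.

Section~2 sets up the conservation laws and proves four lemmas. Section~3 contains the proof of Theorem~\ref{main}.

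\section{Preliminaries}

We write $L:=i\partial_t+\Delta$ and $Z\cdot W:=\operatorname{Re}\langle Z,W\rangle$, where the Hermitian product is linear in $Z$. Points of spacetime are denoted $z=(t,x)$. Besides the Euclidean norm $|z|$, we use $\|z\|:=\max\{|t|^{1/2},|x_1|,\dots,|x_n|\}$. The \emph{unit cylinder} is $\{|t|<1,\ |x|<1\}$. A function or tensor field is \emph{radial} if it is equivariant under $O(n)$. We fix a radial $\varphi\in C_c^\infty(\{|x|<1\})$ with $\varphi\ge0$ and $\int\varphi=1$.

The complex line through $Z\ne0$ is denoted $[Z]$, and
$$
\dist([Z],[W])^2:=2-2\frac{|\langle Z,W\rangle|}{|Z||W|}.
$$
Two elementary facts will be useful. The distance between $[Z_1\otimes Z_2]$ and $[W_1\otimes W_2]$ is at least $\dist([Z_i],[W_i])$ for $i=1,2$. If an orthogonal projection $\Pi$ satisfies $|\Pi Z|\gtrsim|Z|$, then $[W]\mapsto[\Pi W]$ is defined and Lipschitz on a ball of radius $\sim1$ about $[Z]$.

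To a $C^3$ vector-valued function $u$ we associate the densities
$$
\rho:=|u|^2,\quad j_l:=2iu\cdot\partial_lu,\quad\omega:=iu\cdot u_t,\quad K_{ll'}:=\partial_lu\cdot\partial_{l'}u,\quad q_l:=-u_t\cdot\partial_lu,
$$
and we define $g$, $S$, $e$ by
\begin{equation}\label{relations}
\begin{gathered}
(p+2)g=\tfrac12\Delta\rho-\tr K-\omega,\\
S=4K+(2pg-\Delta\rho)\Id,\qquad e=\tfrac12\tr K+g.
\end{gathered}
\end{equation}
Thus $(p+2)g=Lu\cdot u$.

\begin{definition}
A \emph{state} is a tuple $\Theta=(\rho,j,S,e,q)$ of fields on spacetime, where $\rho,e$ are real scalars, $j,q$ are vectors, and $S$ is a symmetric matrix. Its \emph{source} is
$$
\D\Theta:=(\rho_t+\dv j,\ j_t+\dv S,\ e_t+\dv q).
$$
The state associated with a function $u$ is denoted $\Theta[u]$.
\end{definition}

Since $np\ne4$, the relations \eqref{relations} can be solved for $(K,g,\omega)$. Prescribing $\Theta[u]$ is therefore the same as prescribing $(\rho,j,\omega,K,q)$. Direct differentiation gives, as in \cite{T},
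\begin{equation}\label{conservation}
\D\Theta[u]=\bigl(2Lu\cdot iu,\ 4(Lu\cdot\nabla u-\nabla g),\ g_t-Lu\cdot u_t\bigr).
\end{equation}
For a solution to \eqref{equation} we have $g=G(u)$ and $\D\Theta[u]=0$.

States add under orthogonal sums: $\Theta[(u_1,u_2)]=\Theta[u_1]+\Theta[u_2]$. We also need a form of the IMS localization formula. Suppose that the $\chi_\alpha$ are real, that $\sum\chi_\alpha^2=1$, and that $|u_\alpha|^2=\rho$ for all $\alpha$. Then the orthogonal sum of the $\chi_\alpha u_\alpha$ has density $\rho$ and
\begin{equation}\label{IMS}
\begin{split}
(j,\omega,K,q)={}&\sum_\alpha\chi_\alpha^2(j_\alpha,\omega_\alpha,K_\alpha,q_\alpha)\\
&+\rho\sum_\alpha(0,0,\nabla\chi_\alpha\otimes\nabla\chi_\alpha,-\partial_t\chi_\alpha\nabla\chi_\alpha).
\end{split}
\end{equation}

Our states will vary slowly, so that $\Delta\rho$ is negligible in \eqref{relations}. With this in mind, define the linear expressions
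$$
\bar g(\Theta):=\frac{\tr S-8e}{2np-8},\qquad
\M(\Theta):=\begin{pmatrix}\rho&j^{\mathsf T}&0\\ j&S-2p\bar g\Id&0\\0&0&\bar g\end{pmatrix}.
$$
A value of $\Theta$ is \emph{admissible} if $\M(\Theta)$ is positive definite. For a constant state this means that $\rho>0$, $g>0$, and $K>j\otimes j/(4\rho)$. There is no condition on $q$.

States and sources have two scalings, which are compatible with $\D$:
\begin{align*}
\Theta^{v,\ell}&:=v^{4/p}(\rho,vj,v^2S,v^2e,v^3q)(vt/\ell,x/\ell),\\
(\mathsf s_1,\mathsf s_2,\mathsf s_3)^{v,\ell}&:=v^{1+4/p}\ell^{-1}(\mathsf s_1,v\mathsf s_2,v^2\mathsf s_3)(vt/\ell,x/\ell).
\end{align*}
A statement about $\Theta$ \emph{in units $(v,\ell)$} is a statement about the state $\tilde\Theta$ with $\Theta=\tilde\Theta^{v,\ell}$. For example, $\M(\Theta)\ge\Id$ in these units means that
$$
\M(\Theta)\ge\I_v:=v^{4/p}\operatorname{diag}(1,v^2,\dots,v^2).
$$
The case $\ell=1/v$ is the scaling of \eqref{equation}, and in that case we rescale functions $u$ as well. Passing from units $(v,\ell)$ to units $(v,1/v)$ multiplies each derivative by $(v\ell)^{-1}$.

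A radial function $f$ is the divergence of the radial field
$$
\dv^{-1}f:=x\int_0^1f(\tau x)\tau^{n-1}\,d\tau.
$$
If $\int f=0$, then also $\dv^{-1}f=-x|x|^{-n}\int_{|x|}^\infty f(r)r^{n-1}\,dr$.

\begin{lemma}\label{divergence}
Let $\mathsf s$ be a smooth radial source, compactly supported in the unit cylinder, with $\iint\mathsf s_1=\iint\mathsf s_3=0$. Then $\mathsf s=\D\Theta$ for a smooth radial state compactly supported in the unit cylinder, and $\|\Theta\|_{C^l}\lesssim_l\|\mathsf s\|_{C^{l+1}}$ for all $l\ge0$.
\end{lemma}

\begin{proof}
Take $\rho:=\varphi(x)\int_{-1}^t\!\int\mathsf s_1$ and $j:=\dv^{-1}(\mathsf s_1-\rho_t)$. Define $e$ and $q$ from $\mathsf s_3$ in the same way. The radial field $\mathsf s_2-j_t$ is the gradient of a compactly supported function, and we let $S$ be this function times $\Id$.
\end{proof}

Next we construct functions with prescribed densities. Fix a compact interval $I$ and let $B(z,r):=\{z'\in I\times\R^n:\|z'-z\|<r\}$. A \emph{scale} on a relatively open set $\Op\subset I\times\R^n$ is a bounded function $\ell>0$ such that $B(z,4\ell(z))\subset\Op$ and $\frac12\le\ell/\ell(z)\le2$ on this box, for every $z\in\Op$.

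Choose a maximal family of points $z_\alpha$ for which the boxes $B(z_\alpha,\ell(z_\alpha)/10)$ are disjoint. Whitney's construction yields smooth $\chi_\alpha\ge0$, supported in $B_\alpha:=B(z_\alpha,\ell(z_\alpha))$, with
$$
\sum\chi_\alpha^2=1\text{ on }\Op,\qquad|\partial_t^i\nabla^l\chi_\alpha|\lesssim\ell(z_\alpha)^{-2i-l}.
$$
The boxes can be given boundedly many colors so that boxes of the same color are disjoint. These bounds depend only on $n$, $i$, and $l$.

\begin{lemma}\label{nash}
There exist $C_*$ and $m_0$, depending only on $n$, with the following property. Let $l\ge3$, let $\ell$ be a scale on $\Op$, and let $\rho>0,j,\omega,K,q$ be $C^{l+2}$ fields on $\Op$. At each $z\in\Op$, normalize $\ell(z)=\rho(z)=1$ by a parabolic dilation and multiplication by a constant. Assume that after this normalization, at the point $z$,
\begin{itemize}
\item[(a)] the fields and their derivatives of order at most $l+2$ are bounded, uniformly in $z$;
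\item[(b)] the first derivatives of $\rho$ and of $j/\rho$ have size at most $1$;
\item[(c)] $K-j\otimes j/(4\rho)\ge C_*\Id$.
\end{itemize}
Then these fields are the densities of some $u\in C^l(\Op;\C^{m_0})$ whose normalized derivatives of order at most $l$ are uniformly bounded.
\end{lemma}

\begin{proof}
Nash's theorem \cite[Theorem 2]{N} states that a compact manifold with a $C^l$ Riemannian metric, $l\ge3$, has a $C^l$ isometric embedding into $\R^N$, where $N$ depends only on the dimension of the manifold.

We first deduce a uniform version: uniformly positive metrics on $\mathbb T^{n+1}$ that are bounded in $C^{l+1}$ are induced by maps into a fixed $\R^N$ that are bounded in $C^l$. If not, there is a sequence $h_i$ of such metrics for which the infimum of the $C^l$ norms of these maps tends to infinity. After passing to a subsequence, $\|h_i-h\|_{C^l}\le2^{-i^2}$ for some metric $h$. Let $0\le\phi_i\le1$ be disjoint bumps on a circle, of width $\sim2^{-i}$, with $\phi_i(2^{-i})=1$. Then
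$$
h+\sum_i\phi_i(y)(h_i-h)+dy^2
$$
is a $C^l$ metric on $\mathbb T^{n+2}$. Restricting its Nash embedding to the slices $y=2^{-i}$ gives a contradiction. By extension, the uniform version also holds on boxes whose sides have length $\sim1$.

Now fix $\alpha$ and normalize at $z_\alpha$. It suffices to find $u_\alpha$ on $B_\alpha$ with the given $\rho,j,\omega$, and with $K,q$ diminished by the last sum in \eqref{IMS}. Indeed, we may then assign mutually orthogonal target spaces to the colors and add the functions $\chi_\alpha u_\alpha$.

Write $x_0:=t$ and $\xi:=(j/2\rho)(z_\alpha)$, and seek $u_\alpha=\sqrt\rho\,e^{i\xi\cdot x}\zeta$. The requirements become
$$
|\zeta|=1,\qquad i\zeta\cdot\partial_\nu\zeta=\mathsf a_\nu,\qquad\partial_\nu\zeta\cdot\partial_{\nu'}\zeta=h_{\nu\nu'}\quad\text{for }(\nu,\nu')\ne(0,0).
$$
Here $\mathsf a=(\omega/\rho,\,j/2\rho-\xi)$ is bounded in $C^{l+2}$, and $h$ is determined by the data and bounded in $C^{l+1}$. By (b), the spatial part of $\mathsf a$ has $C^1$ norm at most $C(n)$. By (b) and (c), the spatial block of $h$ is at least $(C_*/4-C(n))\Id$.

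Let $\zeta'$ have the $2(n+1)$ components
$$
\Bigl(\frac1{4(n+1)}\pm\frac{\mathsf a_\nu}{2\Lambda_\nu}\Bigr)^{1/2}e^{\pm i\Lambda_\nu x_\nu},\qquad0\le\nu\le n,
$$
where $\Lambda_\nu:=4(n+1)(1+\|\mathsf a_\nu\|_{C^1})$. Then $|\zeta'|^2=\frac12$, $i\zeta'\cdot\partial_\nu\zeta'=\mathsf a_\nu$, and the spatial gradient of $\zeta'$ has size at most $C(n)$. Take $C_*$ large, and let the free entry $h_{00}$ be a large constant. Then $h-d\zeta'\cdot d\zeta'$ is uniformly positive, so it is induced by a map $y$ into $\R^N$ that is bounded in $C^l$. With $r^2:=1/(2N)$, the real-valued map
$$
\zeta'':=\bigl(r\cos(y_i/r),\,r\sin(y_i/r)\bigr)_{i\le N}
$$
induces the same metric and has $|\zeta''|^2=\frac12$. We take $\zeta:=(\zeta',\zeta'')$.
\end{proof}

Our potential will be a modification of an explicit one. Given $0<c_-<c_+$, define on $\C^2\otimes\C^N=\{(U_-,U_+)\}$, for any $N$,
$$
Y(U):=c_-|U_-|^2+c_+|U_+|^2,\qquad G_0:=Y^{1+p/2}.
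$$
Then
\begin{equation}\label{F0}
\nabla G_0(U)=(p+2)Y(U)^{p/2}(c_-U_-,c_+U_+).
\end{equation}
The next lemma realizes constant states by exact solutions whose direction in the target records the position in spacetime.

\begin{lemma}\label{plane}
Let $\K$ be a compact set of admissible values and let $M\ge1$ be an integer. There exist $c_\pm$ and $m_1$ such that for every $\Theta\in\K$ and $X\ge1$ there is a solution $\Psi:\R^{1+n}\to\C^2\otimes\C^{m_1}$ to $L\Psi=\nabla G_0(\Psi)$ with $\Theta[\Psi]\equiv\Theta$. Uniformly in $\Theta$ and $X$, the derivatives of $\Psi$ are bounded, the differential of $[\Psi]$ is bounded below, and
\begin{equation}\label{clock}
\dist([\Psi(z)],[\Psi(z')])\gtrsim X^{-2/M}\min\{1,|z-z'|\}\quad\text{if }\|z-z'\|\le X.
\end{equation}
\end{lemma}

\begin{proof}
Choose $c_\pm$ so that $c_-<g^{2/(p+2)}/\rho<c_+$ on $\K$. We can then write $\rho=\rho_-+\rho_+$ and $g^{2/(p+2)}=c_-\rho_-+c_+\rho_+$ with $\rho_\pm>0$. Put $V_\pm:=(p+2)g^{p/(p+2)}c_\pm$. Given finitely many frequencies $\xi$ with probabilities $\mathsf p_\xi$, the function
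$$
\Psi:=\bigl(\sqrt{\rho_\pm}\,e^{-iV_\pm t}\bigr)_\pm\otimes\bigl(\sqrt{\mathsf p_\xi}\,e^{i(\xi\cdot x-|\xi|^2t)}\bigr)_\xi
$$
solves the equation and has the prescribed $\rho$ and $g$. Its other densities are
$$
j=2\rho\,\mathbb E\xi,\qquad K=\rho\,\mathbb E(\xi\otimes\xi),\qquad q=\rho\,\mathbb E(|\xi|^2\xi)+(p+2)g\,\mathbb E\xi.
$$
We must therefore prescribe the mean of $(\xi,\xi\otimes\xi,|\xi|^2\xi)$. By admissibility, the prescribed covariance is positive definite.

Such a mean is an interior point of the convex hull of $\{(\xi,\xi\otimes\xi,|\xi|^2\xi):\xi\in\R^n\}$. Indeed, a nonzero affine function that is nonnegative on this set has no cubic part. It is thus a nonnegative polynomial of degree at most two, and its prescribed mean is positive. By compactness, one finite set of frequencies serves for a neighborhood of $\K$.

We may consequently reserve a fixed small probability for each of the additional frequencies $0$ and $\pm\sigma e_l$, where $1\le l\le n$ and $\sigma\in\{X^{-i/M}:0\le i\le M\}$. Relative to the frequency $0$, their phases are $\pm\sigma x_l-\sigma^2t$. The choice $\sigma=1$ gives the bound on the differential, and also \eqref{clock} when $\|z-z'\|\le1$. Otherwise, choose $\sigma$ with $X^{-1/M}\le\sigma\|z-z'\|\le1$. Between $z$ and $z'$, one of these phases then changes by an amount whose modulus lies in $[X^{-2/M},2]$.
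\end{proof}

Finally, we need a smooth solution near spatial infinity. Following an idea of Cazenave and Naumkin \cite{CN}, we avoid the singularity of $G_0$ at the origin by using data that never vanishes.

\begin{lemma}\label{exterior}
Let $\alpha>\frac n2$. Let $\psi_0$ be smooth, nowhere zero, and equal to $|x|^{-\alpha}$ times a constant vector for large $|x|$. For every $l$ there exist $T>0$ and a solution $\psi\in C([-T,0];H^l_x)\cap C^l_{t,x}$ to $L\psi=\nabla G_0(\psi)$ such that $|\psi(t)-\psi_0|/|\psi_0|\to0$ uniformly in $x$ as $t\to0$.
\end{lemma}

\begin{proof}
Let $S^\sigma$ denote the symbols of order $\sigma$ in $x$. Since $\alpha p>2$, solving the equation as a formal series $\sum t^i\psi_i$ gives $\psi_i\in S^{-\alpha-2i}$. For small $t$, the partial sum $\tilde\psi$ over $i\le N$ satisfies $|\tilde\psi|\sim\langle x\rangle^{-\alpha}$. By Taylor's formula, its error in the equation is bounded in $S^{-\alpha-2N}$, and hence in
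$$
\Sigma^N:=\{\phi:\ x^\beta\partial^{\beta'}\phi\in L^2\text{ for }|\beta|+|\beta'|\le N\}.
$$
The group $e^{it\Delta}$ is locally bounded on $\Sigma^N$. For large $N$, the norm of $\Sigma^N$ controls $\|\langle x\rangle^\alpha\partial^\beta\phi\|_\infty$ for all $|\beta|\le N/2$. By homogeneity and the chain rule, $\phi\mapsto\nabla G_0(\tilde\psi+\phi)-\nabla G_0(\tilde\psi)$ is then Lipschitz on a small ball in $\Sigma^N$. To see this, estimate the most differentiated factor of $\phi$ in weighted $L^2$, and every other factor, with its weight $\langle x\rangle^\alpha$, in $L^\infty$. A contraction argument now gives $\psi=\tilde\psi+\phi$ with $\phi\in C_t\Sigma^N$ and $\phi(0)=0$. Regularity in time follows from the equation.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We place the singularity at the origin of spacetime. Fix $1<\mu<\frac{np}4$ and set
$$
a:=\tfrac{4\mu}p<n,\qquad\gamma:=1+\mu,\qquad d(z):=|x|+|t|^{1/\gamma},\qquad\bar k:=k+6.
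$$
Let $\Theta_0$ be the constant state with $\rho=g=1$, $K=\Id$, and $j=q=0$.

\subsection{Construction of the solution}

The following proposition describes the blowup at the level of the conservation laws. We postpone its proof to Section~\ref{sec:prop}. In its statement $v:=\rho^{p/4}$, where $\rho$ is the density of $\Theta$, and \emph{natural units at $z$} are the units $(v(z),1/v(z))$.

\begin{proposition}\label{state}
There exist $s_*\in(s_c,1)$, $\kappa\in(0,1)$, and a compact set $\K$ of admissible values with the following property. For every $\eps>0$ and all sufficiently large $R$, there exist $T>0$, a smooth state $\Theta$ on $([-T,0]\times\R^n)\setminus\{0\}$, and a smooth scalar function $w\in C([-T,0);H^{s_*}_x)$ such that:
\begin{itemize}
\item[(i)] $\Theta=\Theta_0$ for $|x|\ge R/2$, and $v(z)\gtrsim1+d(z/R)^{-\mu}$ uniformly in $\eps$ and $R$.
\item[(ii)] In natural units at any $z$, we have $\Theta(z)\in\K$, and the derivatives of $\Theta$ of orders $1,\dots,\bar k$ at $z$ have size at most $\eps v(z)^{-\kappa}$.
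\item[(iii)] $\D\Theta+\D\Theta[w]=0$ for $t<0$.
\item[(iv)] On the support of $Lw$ we have $|x|\lesssim|t|^{1/\gamma}$. There, in natural units, $w$ and its derivatives of order at most $\bar k$ are $O(v^{-\kappa})$.
\item[(v)] $|w|\lesssim\min\{\rho^{1/2},|x|^{-\frac n2-\kappa}\}$.
\end{itemize}
The constants in {\rm(iv)} and {\rm(v)} may depend on $R$.
\end{proposition}

Fix an integer $M>24k(n+2)/\kappa$, and apply Lemma~\ref{plane} to $\K\cup\{2\Theta_0\}$. This determines $G_0$. We will choose large constants $C_1$, $X_0$, $R$, and $1/T$, in this order. We use the proposition with $\eps=X_0^{-3}$; its conclusions persist when $T$ is decreased. Put
$$
I:=[-T,0],\qquad\Op:=(I\times\{|x|<R\})\setminus\{0\},\qquad X(z):=X_0v(z)^{\kappa/3}.
$$
The bound in (ii) is then $X^{-3}$. By a continuity argument, $B(z,4X(z)/v(z))$ avoids the origin, and on this box $\Theta$ varies by $O(X^{-1})$ in natural units at $z$. In particular, $X/v$ is a scale.

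We build the collapsing part $U$ of the solution from three pieces.

\medskip\noindent\emph{Step 1: The exterior.}
Let $\Psi$ be given by Lemma~\ref{plane} for the state $2\Theta_0$, with $4R$ in place of $X$. Let $\psi_0:=(\chi\Psi(0),\phi)$, where $\chi\in C_c^\infty$ equals $1$ for $|x|\le3R$. The additional scalar component $\phi$ is smooth, vanishes for $|x|\le2R$, is positive elsewhere, and equals $|x|^{-\frac n2-\kappa}$ near infinity. Let $\psi$ be the solution from Lemma~\ref{exterior}, with $l$ large.

By the equation, the derivatives of $\psi$ and of $(\Psi,0)$ agree at $t=0$ for $|x|\le2R$. Hence
\begin{equation}\label{psi state}
\|\Theta[\psi]-2\Theta_0\|_{C^{\bar k}(I\times\{|x|\le2R\})}\to0\quad\text{as }T\to0.
\end{equation}
Moreover, for small $T$ the map $[\psi]$ embeds $I\times\{|x|\le2R\}$. Because of the component $\phi$, its values for $|x|\ge2R$ stay a positive distance from its values for $|x|\le R$. Thus
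\begin{equation}\label{psi embeds}
\dist([\psi(z)],[\psi(z')])\gtrsim_R\min\{1,|z-z'|\}\quad\text{for }z\in\overline\Op,\ z'\in I\times\R^n.
\end{equation}

\medskip\noindent\emph{Step 2: Plane waves.}
Take the Whitney partition $\{\chi_\alpha\}$ of $(I\times\R^n)\setminus\{0\}$ for the scale $X/v$. Retain only the indices with $|x_\alpha|\le R/2$. For large $R$, the retained functions vanish for $|x|\ge2R/3$, and their squares sum to $1$ for $|x|\le R/3$.

Write $v_\alpha:=v(z_\alpha)$ and $X_\alpha:=X(z_\alpha)$. Number the retained indices $\alpha=1,2,\dots$ in order of increasing $v_\alpha$. Comparing volumes gives $\alpha\lesssim_{R,T}v_\alpha^{n+2}$.

We give each box a label. List the nonzero points $y_\alpha$ of $\Z^M$ in order of increasing length, and let $l_\alpha\in\C^{1+M}$ be the unit vector in the direction $(1,y_\alpha/|y_\alpha|^2)$. The inverted points are at distance $|y_\alpha-y_\beta|/(|y_\alpha||y_\beta|)\ge\frac12|y_\alpha|^{-2}$ from one another. Since $|y_\alpha|\lesssim\alpha^{1/M}$, we get
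\begin{equation}\label{labels}
\dist([l_\alpha],[l_\beta])\gtrsim_{R,T}v_\alpha^{-2(n+2)/M}\qquad\text{for all }\beta\ne\alpha.
\end{equation}

In natural units at $z_\alpha$, let $\Psi_\alpha$ be given by Lemma~\ref{plane} for the value $\Theta(z_\alpha)$ and the parameter $2X_\alpha$. Define
$$
U_1:=\sum_\alpha\tilde\chi_\alpha\,\Psi_\alpha\otimes l_\alpha\otimes e_{c(\alpha)},\qquad\tilde\chi_\alpha:=(1-X_\alpha^{-1/2})^{1/2}\chi_\alpha,
$$
where $c(\alpha)$ is the color of the box and the vectors $e_c$ are orthonormal. Set
$$
\vartheta:=1-\sum_\alpha\tilde\chi_\alpha^2,\qquad\Theta':=\Theta-\Theta[U_1]+\tfrac12\Theta[\psi]-\Theta_0.
$$
Then $\vartheta\gtrsim X^{-1/2}$ everywhere, and $\vartheta\sim X^{-1/2}$ for $|x|\le R/3$.

The densities of $\Psi_\alpha$ are constant. Hence $\Theta[\tilde\chi_\alpha\Psi_\alpha]-\tilde\chi_\alpha^2\Theta(z_\alpha)$ is a quadratic expression in $\tilde\chi_\alpha$ with constant coefficients, each term of which contains a derivative. In natural units every derivative of $\tilde\chi_\alpha$ is $O(X^{-1})$. Using (ii) and \eqref{psi state}, with $T$ small, we obtain in natural units at any $z\in\Op$
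\begin{equation}\label{remainder}
\Theta'=\vartheta\Theta+O(X^{-1}),\qquad\partial^\beta\Theta'=O(X^{-1})\quad\text{for }1\le|\beta|\le\bar k.
\end{equation}
The constants here do not depend on $X_0$, $R$, or $T$. Thus $\Theta'/\vartheta(z)$ is within $O(X_0^{-1/2})$ of $\K$ at $z$, and its derivatives there are $O(X_0^{-1/2})$.

\medskip\noindent\emph{Step 3: The remainder.}
Let $\theta(x):=\theta_0(|x|/R)$. Here $\theta_0:[0,1)\to(0,\frac\pi4]$ is smooth, equals $\frac\pi4$ on $[0,\frac34]$, and equals $(1-r)^\sigma$ near $r=1$, with $\sigma=\sigma(n,k)$ a large integer. We set $\theta_0=0$ on $[1,\infty)$. Note that $2\Theta'=\Theta[\psi]$ wherever $\nabla\theta\ne0$.

Take the densities $(\rho',j',\omega',K',q')$ of the state $2\Theta'$ on $\Op$, and replace $\omega'$ and $K'$ by
\begin{equation}\label{edge}
\omega'+8(1-s_c)\frac{|\nabla\theta|^2}{\sin^2\theta}\qquad\text{and}\qquad K'+\frac{4|\nabla\theta|^2\Id-\rho'\,\nabla\theta\otimes\nabla\theta}{\sin^2\theta}.
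\end{equation}
We apply Lemma~\ref{nash} to the resulting fields, with $l=k+2$ and the scale
$$
\ell:=\min\Bigl\{\frac{C_1}v,\frac{R-|x|}{10n}\Bigr\}.
$$
Let us check its hypotheses. Condition (a) follows from \eqref{remainder} and the form of $\theta$. By \eqref{remainder},
$$
K'-j'\otimes j'/(4\rho')\gtrsim\rho'v^2\Id.
$$
Also $\rho'\le3$ where $\nabla\theta\ne0$, so \eqref{edge} increases $K'$ by at least $|\nabla\theta|^2\sin^{-2}\theta\,\Id$. Where $\ell=C_1/v$, condition (c) therefore holds if $C_1$ is large. Elsewhere $R-|x|\lesssim C_1$. There the increase is at least $\sigma^2(R-|x|)^{-2}\Id$, and (c) holds because $\sigma$ is large. Finally, (b) follows from \eqref{remainder} once $X_0$ is large depending on $C_1$.

Let $U_2$ be the function given by the lemma, and define
$$
U:=(\cos\theta\,\psi,\ U_1,\ \sin\theta\,U_2),\qquad u:=(U,w).
$$
We regard $U$ as taking values in a space $\C^2\otimes\C^N$, with $\phi$ and $U_2$ counted among the components of $U_-$. Near $|x|=R$, the derivatives of $\sin\theta\,U_2$ of order at most $k+2$ are $O((R-|x|)^{\sigma-2k-4})$. Extending this function by zero, we get $U\in C^{k+2}((I\times\R^n)\setminus\{0\})$.

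For $|x|\le3R/4$, additivity gives $\Theta[U]=\Theta[\psi]+\Theta-\Theta_0$. For $|x|\ge3R/4$, by \eqref{IMS}, the densities of $U$ are those of $\psi$, except that $K$ is increased by $4|\nabla\theta|^2\Id$ and $\omega$ by $8(1-s_c)|\nabla\theta|^2$. By \eqref{relations}, this lowers $g$ by $\frac8p|\nabla\theta|^2$ and leaves $S$ unchanged. Hence everywhere
\begin{equation}\label{total}
\Theta[U]=\Theta[\psi]+\Theta-\Theta_0+(0,0,0,4s_c|\nabla\theta|^2,0).
\end{equation}
The last term is independent of time, so (iii) yields
\begin{equation}\label{exact}
\D\Theta[u]=0.
\end{equation}
From \eqref{total}, (ii), and (v) we also get, for $R$ large and $T$ small,
\begin{equation}\label{sizes}
|U|^2\sim\rho\ \text{ and }\ g[U]\gtrsim\rho^{1+p/2}\ \text{ on }\overline\Op\setminus\{0\},\qquad|w|\le C_0|U|\ \text{ everywhere}.
\end{equation}
These constants do not deteriorate as $T$ decreases. By (i) and (iv), $Lw$ becomes uniformly small in natural units as $T\to0$. We now fix $T$ so small that on $\overline\Op\setminus\{0\}$,
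\begin{equation}\label{positive}
g[u]+Lw\cdot(w'-w)\gtrsim\rho^{1+p/2}\qquad\text{whenever }|w'|\le3C_0|U|.
\end{equation}

\subsection{Construction of the potential}

In this subsection, constants may depend on all the parameters chosen so far. Define
$$
\tilde f:=Lu-(\nabla G_0(U),0),\qquad\tilde g:=g[u]-G_0(U).
$$
Both vanish for $|x|\ge R$. They involve $w$ only on the support of $Lw$, so they are $C^k$ up to $t=0$ away from the origin. By \eqref{conservation}, \eqref{exact}, and the homogeneity of $G_0$,
\begin{equation}\label{compatible}
\tilde f\cdot u=(p+2)\tilde g,\qquad\tilde f\cdot iu=0,\qquad\tilde f\cdot du=d\tilde g.
\end{equation}
These are the identities needed for $\tilde f$ to be the gradient of a homogeneous function along the image of $u$. The next lemma shows that $\tilde f$ is small compared with the distance between different parts of that image.

\begin{lemma}\label{geometry}
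Let $z\in\overline\Op\setminus\{0\}$, and work in natural units at $z$. On a neighborhood of $z$ of fixed size, $U$ is bounded in $C^{k+2}$ and
\begin{equation}\label{small force}
\|\tilde f\|_{C^k}+\|\tilde g\|_{C^k}\lesssim v(z)^{-\kappa/12}.
\end{equation}
The differential of $[U]$ at $z$ is bounded below, and for every $z'\in(I\times\R^n)\setminus\{0\}$,
\begin{equation}\label{injective}
\dist([U(z)],[U(z')])\gtrsim v(z)^{-2(n+2)/M}\min\{1,|z-z'|\}.
\end{equation}
\end{lemma}

\begin{proof}
For $R/4\le|x|\le R$, the claims follow from compactness and \eqref{psi embeds}, by projecting onto the component $\cos\theta\,\psi$.

Let $|x|\le R/4$. In $C^{k+2}$ we have $\psi=O(v^{-2/p})$ and $U_2=O(\vartheta^{1/2})$, and both bounds are $O(v^{-\kappa/12})$. For the boundedly many indices $\alpha$ present near $z$,
$$
L(\tilde\chi_\alpha\Psi_\alpha)=\tilde\chi_\alpha\nabla G_0(\Psi_\alpha)+O(X^{-1}).
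$$
The constants $Y(\Psi_\alpha)=\bar g(\Theta(z_\alpha))^{2/(p+2)}$ agree up to $O(X^{-1})$. It follows that $Y(U)=Y(\Psi_\alpha)+O(v^{-\kappa/12})$ in $C^k$. Now \eqref{F0} gives $LU-\nabla G_0(U)=O(v^{-\kappa/12})$ in $C^k$. Together with (iv) and the first identity in \eqref{compatible}, this proves \eqref{small force}.

Choose $\alpha$ with $\chi_\alpha(z)\gtrsim1$, and project $U$ onto the part of $U_1$ with color $c(\alpha)$. At $z$ this projection has size $\gtrsim1$. Near $z$ it has direction $[\Psi_\alpha\otimes l_\alpha]$, which gives the bound on the differential. At $z'$ the projection either vanishes or has direction $[\Psi_\beta(z')\otimes l_\beta]$ for a single $\beta$. If it vanishes, the distance in \eqref{injective} is $\gtrsim1$. If $\beta\ne\alpha$ we use \eqref{labels}, and if $\beta=\alpha$ we use \eqref{clock}.
\end{proof}

We first define the potential locally. Fix $z_0\in\overline\Op\setminus\{0\}$ and use natural units at $z_0$. If necessary, extend $U$, $\tilde f$, and $\tilde g$ across the endpoints of $I$ with comparable norms. By Lemma~\ref{geometry} and the inverse function theorem, there is a map $\mathsf z$, defined and bounded in $C^k$ on a ball of fixed radius about $[U(z_0)]$, such that $\mathsf z([U(z)])=z$ for $|z-z_0|\le c$. For $Z=(U',w')$ with $[U']$ in this ball, put
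$$
\mathsf z:=\mathsf z([U']),\qquad\zeta:=\frac{\langle U',U(\mathsf z)\rangle}{|U(\mathsf z)|^2},
$$
and
\begin{equation}\label{local}
G_{z_0}(Z):=|\zeta|^{p+2}\bigl[\tilde f(\mathsf z)\cdot\zeta^{-1}Z-(p+1)\tilde g(\mathsf z)\bigr].
\end{equation}
This function satisfies \eqref{homog}. Its $C^k$ norm on $\{|U'|\sim1,\ |w'|\le3C_0|U'|\}$ is $O(v(z_0)^{-\kappa/12})$.

Let $|z-z_0|\le c$, with $t<0$, and take $Z=u(z)$. Then $(\mathsf z,\zeta)=(z,1)$. By \eqref{compatible}, the right-hand side of \eqref{local} is stationary at this point with respect to $|\zeta|$, $\arg\zeta$, and $\mathsf z$. For the last variable, note that $d\tilde f\cdot u=(p+1)d\tilde g$. Therefore
\begin{equation}\label{jet}
G_{z_0}(u(z))=\tilde g(z),\qquad\nabla G_{z_0}(u(z))=\tilde f(z).
\end{equation}

Set $\delta(z_0):=c'v(z_0)^{-2(n+2)/M}$ with $c'$ small. By \eqref{injective},
\begin{equation}\label{near}
\dist([U(z)],[U(z_0)])\le10\delta(z_0)\ \Longrightarrow\ |z-z_0|\le c\ \text{ and }\ \tfrac12\le\frac{\delta(z)}{\delta(z_0)}\le2.
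\end{equation}
At $Z=(U(z_0),w')$, the value of $G_0+G_{z_0}$ is the left-hand side of \eqref{positive}. By the uniform $C^1$ bounds, we may decrease $c'$ so that
\begin{equation}\label{local positive}
G_0(U')+G_{z_0}(Z)>0\quad\text{if }\dist([U'],[U(z_0)])\le2\delta(z_0),\ |w'|\le3C_0|U'|.
\end{equation}

We now glue. Choose a maximal family of points $z_i\in\overline\Op\setminus\{0\}$ such that the balls of radius $\delta(z_i)/4$ about $[U(z_i)]$ are disjoint. Since projective space is compact, $v(z_i)\to\infty$. By \eqref{near}, the open balls $\mathcal B_i$ with the same centers and radii $\delta(z_i)$ cover $[U(\overline\Op\setminus\{0\})]$. For the same reason, each doubled ball $2\mathcal B_i$ meets boundedly many others, all of comparable radius.

Let $0\le\phi_i\le1$ be standard bumps that equal $1$ on $\mathcal B_i$ and are supported in $2\mathcal B_i$. Put $\eta_i:=\phi_i\prod_{i'<i}(1-\phi_{i'})$. Then $\sum\eta_i\le1$, with equality on $\bigcup\mathcal B_i$. On $\{|U'|\sim1,\ |w'|\le3C_0|U'|\}$, our choice of $M$ gives
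$$
\|\eta_iG_{z_i}\|_{C^k}\lesssim v(z_i)^{\frac{2k(n+2)}M-\frac\kappa{12}}\longrightarrow0.
$$
By bounded overlap, $\tilde G:=\sum\eta_i([U'])G_{z_i}$ converges in $C^k$ on this set.

By \eqref{jet} and \eqref{near}, we have $\nabla\tilde G(u(z))=\tilde f(z)$ for all $z\in[-T,0)\times\R^n$. This includes the points with $|x|>R$, where $\tilde f$ and $\tilde g$ vanish. By \eqref{local positive}, $G_0+\tilde G$ is a convex combination of positive numbers when $U'\ne0$ and $|w'|\le3C_0|U'|$.

Let $\chi$ be a smooth function of $|w'|^2/|Z|^2$ with values in $[0,1]$, equal to $1$ for $|w'|\le2C_0|U'|$ and supported in $|w'|<3C_0|U'|$. Then
$$
G(Z):=\chi\,\bigl(G_0(U')+\tilde G(Z)\bigr)+(1-\chi)|Z|^{p+2}
$$
is a defocusing potential of class $C^k$. By \eqref{sizes}, $Lu=\nabla G(u)$ on $[-T,0)\times\R^n$.

On a compact subinterval of $[-T,0)$, the function $U$ differs from $(\psi,0,0)$ by a compactly supported $C^{k+2}$ function. On the same interval, $w$ solves the linear equation with $H^{s_*}_x$ data and a smooth compactly supported forcing term. Thus $u$ belongs to $C_tH^{s_*}_x$ and to all Strichartz spaces at this regularity, so it is the solution furnished by the local theory. Finally, \eqref{sizes} and (i) give
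$$
\int|u(t,x)|^{np/2}\,dx\gtrsim\int_{|x|\le|t|^{1/\gamma}}v^n\,dx\gtrsim|t|^{-n(\mu-1)/\gamma}.
$$
After a translation in time, this proves Theorem~\ref{main}.

\subsection{Proof of Proposition~\ref{state}}\label{sec:prop}

We need two building blocks. The first is a self-similar collapse, driven by an energy source near the origin. Write $\varphi_{(t)}(x):=|t|^{-n/\gamma}\varphi(x/|t|^{1/\gamma})$.

\begin{lemma}\label{collapse}
There is a smooth radial admissible state $\Theta_*$ on $\{t\le0\}\setminus\{0\}$ such that $\Theta_*^{\ell^{-\mu},\ell}=\Theta_*$ for all $\ell>0$ and
$$
\D\Theta_*=(0,0,\E'(t)\varphi_{(t)}),\qquad\E(t):=\int e_*\,dx=c|t|^{-(a+2\mu-n)/\gamma}.
$$
Here $c>0$ and $a+2\mu>n$.
\end{lemma}

\begin{proof}
We prescribe the motion of a radial fluid and solve for its pressure. The shell with label $y>0$ has mass $y^{n-a-1}dy$ and radius
$$
r(t,y):=y\,\xi(|t|y^{-\gamma}).
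$$
The function $\xi$ will be smooth and positive on $[0,\infty)$. It will satisfy $\xi-\gamma\tau\xi'>0$, so that $r_y>0$, and it will equal $\tau^\beta$ for large $\tau$, where $\beta:=a/(n\gamma)$. Define $\rho$ and $j$ by $\rho\,r^{n-1}r_y=y^{n-a-1}$ and $j=\rho\,r_t\,x/|x|$. Then $\rho_t+\dv j=0$. The momentum equation holds with $S:=j\otimes j/\rho+\varpi\Id$, where
$$
\varpi(t,r(t,y)):=\int_y^\infty(\xi''\xi^{1-n})(|t|\tilde y^{-\gamma})\,\tilde y^{1-2\gamma-a}\,d\tilde y.
$$
Near $x=0$ we have $r=y^{1-a/n}|t|^\beta$. There $\rho$ is independent of $x$, the velocity is $\beta x/t$, and $\varpi$ is quadratic in $x$. Hence all these fields are smooth away from the spacetime origin.

A change of variables shows that $\varpi>0$ everywhere, provided that $\xi''(0)>0$ and
\begin{equation}\label{pressure}
\int_0^\tau\xi''(\sigma)\,\xi(\sigma)^{1-n}\,\sigma^{\frac{a+2\mu}\gamma-1}\,d\sigma>0\qquad\text{for }0<\tau\le\infty.
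\end{equation}
For large $\sigma$ the integrand is a multiple of $\sigma^{-1-2(1-a/n)/\gamma}$, which is integrable.

To choose $\xi$, let $\xi_0$ be smooth, positive, and convex, with $\xi_0=1+\tau^2$ near $0$ and $\xi_0=\tau$ for large $\tau$. Then $\tau\xi_0'\le\xi_0$. Since $\gamma\beta<1$, the function $\xi_0^\beta$ meets every requirement except possibly \eqref{pressure}. Its second derivative is positive on some interval $[0,\tau_0]$. Let $\phi$ vanish on $(-\infty,0]$, with $\phi''$ a nonzero, nonnegative bump in $(0,1)$, and set
$$
\xi:=\xi_0^\beta+\phi(\Lambda(\tau_0-\tau)).
$$
The added term is nonnegative, nonincreasing, and convex, so the earlier requirements persist. The integrand in \eqref{pressure} is positive on $(0,\tau_0]$, and its integral over this interval is $\gtrsim\Lambda$. For $\sigma\ge\tau_0$ it does not depend on $\Lambda$. Thus \eqref{pressure} holds for large $\Lambda$.

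Define $e_*$ by requiring $\bar g=\varpi/(4p)$. The state is then admissible, and $e_*>0$. Since $e_*\sim d^{-a-2\mu}$ and $a+2\mu>\frac4p+2>n$, the total energy has the stated form. Finally, set $q:=\dv^{-1}(\E'\varphi_{(t)}-\partial_te_*)$. The argument has integral zero, so the second formula for $\dv^{-1}$ shows that $q$ is smooth up to $t=0$ for $x\ne0$.
\end{proof}

The second block produces a concentration of energy $1/A$ and then removes it, all within an arbitrarily short time. The surrounding medium is disturbed by an amount that does not depend on this time.

\begin{lemma}\label{block}
There exists $A=A(n,p)\ge1$ with the following property. Let $V\ge20$ and define $\lambda$ by $V^{2+4/p}\lambda^n=1/A$. Then there is a smooth radial state $\Theta_{\rm b}$, compactly supported in $\{|t|<1/V,\ |x|<1\}$, such that $\D\Theta_{\rm b}=0$ and
$$
\M(\Theta_{\rm b})\ge\I_V\mathbf 1_{\{|t|<\lambda/V,\,|x|<\lambda\}}-\tfrac14\I_1\mathbf 1_{\{|t|<1/V,\,|x|<1\}}.
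$$
\end{lemma}

\begin{proof}
Note that $\lambda<1/V$, because $2+\frac4p>n$. Let $\phi\ge0$ be smooth, radial, and positive exactly on $\{|x|<3\}$. Consider the state of a freely streaming gas,
$$
\Upsilon:=\int\bigl(1,\xi,\xi\otimes\xi,\tfrac18|\xi|^2,\tfrac18|\xi|^2\xi\bigr)\,\phi(x-t\xi)\phi(\xi)\,d\xi.
$$
It has $\D\Upsilon=0$ and $\bar g=0$. The upper $(n+1)\times(n+1)$ block of $\M(\Upsilon)$ is nonnegative, and it is positive definite for $|t|,|x|\le2$. Subtract from the energy density a small radial bump $\phi_1\ge0$ that is supported in $\{|t|,|x|<2\}$ and positive on the closed unit cylinder. This makes $\bar g$ positive on that cylinder. After multiplying $\Upsilon$ and $\phi_1$ by a large constant,
$$
\M\bigl(\Upsilon-(0,0,0,\phi_1,0)\bigr)\ge\I_1\mathbf 1_{\{|t|,|x|<1\}}.
$$

Write $f_\lambda(z):=\lambda^{-n}f(z/\lambda)$. Let $0\le\chi(t)\le1$ equal $1$ for $|t|\le\frac1{10}$ and vanish for $|t|\ge\frac15$. Then $\chi\Upsilon_\lambda$ is compactly supported in the unit cylinder. For any polynomial $h$,
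$$
\lambda^{-n}\int h(\xi)\,\phi\Bigl(\frac{x-t\xi}\lambda\Bigr)\phi(\xi)\,d\xi=|t|^{-n}\int(h\phi)\Bigl(\frac{x-\lambda y}t\Bigr)\phi(y)\,dy.
$$
It follows that $\D(\chi\Upsilon_\lambda)=\chi'\,(\rho_\lambda,j_\lambda,e_\lambda)$ is bounded in $C^1$, \emph{uniformly in $\lambda$}. Its first and third components have integral zero, since the gas conserves mass and energy. By Lemma~\ref{divergence}, it equals $\D\Upsilon'$ for a uniformly bounded state $\Upsilon'$.

Put $e':=-(\phi_1)_\lambda+\varphi(x)\int(\phi_1)_\lambda\,dx$. The second term is also uniformly bounded. The state
$$
(\rho,j,S,e,q):=\chi\Upsilon_\lambda-\Upsilon'+(0,0,0,e',-\dv^{-1}\partial_te')
$$
has no source and is compactly supported in the unit cylinder. There it satisfies $\M\ge\lambda^{-n}\I_1\mathbf 1_{\{|t|,|x|<\lambda\}}-C\I_1$, with $C\ge1$ independent of $\lambda$. We take $A:=4C$ and
$$
\Theta_{\rm b}:=A^{-1}(V^{-2}\rho,V^{-1}j,S,e,Vq)(Vt,x).
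$$
This state has no source either. The last operation replaces $\M$ by $A^{-1}D\M D$, where $D:=\operatorname{diag}(V^{-1},1,\dots,1)$. Since $A^{-1}\lambda^{-n}D^2=\I_V$ and $D^2\le\I_1$, the lemma follows.
\end{proof}

We now assemble the state $\Theta$ and the wave $w$.

\medskip\noindent\emph{Step 1: Trees of concentration events.}
Choose $\Gamma\ge2$ and then an integer $b$ such that
\begin{equation}\label{parameters}
\Gamma^{2-2s_c}\ge2^{n+1}A,\qquad b\ge2A\,\Gamma^{4(n+\bar k+2)}.
\end{equation}
We use Lemma~\ref{block} with $V:=4b$. This order of choices is possible because $A$ does not depend on $V$.

A \emph{node} is a cylinder $Q=\{|t-t_Q|<\tau_Q,\ |x|<\ell_Q\}$. We set
$$
v_Q:=\ell_Q/\tau_Q,\qquad N_Q:=v_Q\ell_Q,\qquad E_Q:=v_Q^{2+4/p}\ell_Q^n=v_Q^{2-2s_c}N_Q^n,
$$
and call $(v_Q,\ell_Q)$ the units of $Q$. The $b$ \emph{children} $Q'$ of $Q$ are given by
$$
v_{Q'}=Vv_Q,\qquad\ell_{Q'}=\lambda\ell_Q,\qquad t_{Q'}=t_Q+2i\tau_Q/V\quad(0\le i<b).
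$$
The intervals $|t-t_{Q'}|<\tau_Q/V$ are disjoint and lie in $|t-t_Q|<\tau_Q/2$. Also $E_{Q'}=E_Q/A$ and $N_{Q'}=V\lambda N_Q<N_Q$.

For $\nu\ge0$ let
$$
t_\nu:=-(1-\eta)^\nu,\qquad d_\nu:=|t_\nu|^{1/\gamma},\qquad\Delta_\nu:=\E(t_{\nu+1})-\E(t_\nu).
$$
Since $\Delta_\nu\lesssim\eta\E(t_\nu)$, we can fix $\eta>0$ so small that
\begin{equation}\label{window}
\M(0,0,0,\sigma\varphi_{(t)},0)\ge-\tfrac14\M(\Theta_*)\quad\text{if }t\in[t_\nu,t_{\nu+1}]\text{ and }|\sigma|\le\Delta_\nu.
\end{equation}
Fix a node $Q_0\subset\{t_0<t<t_1,\ |x|<|t|^{1/\gamma}\}$, with $v_{Q_0}$ so small that $\M(\Theta_*)\ge4\I_{v_{Q_0}}$ on $Q_0$. Its images $Q_\nu$ under $(t,x)\mapsto(d_\nu^\gamma t,d_\nu x)$ are the \emph{roots}. They obey the corresponding inequality, and $E_{Q_\nu}\sim\Delta_\nu$.

Now dilate spacetime by the factor $R$, that is, apply $(\cdot)^{1,R}$ to $\Theta_*$. We keep the names $\Theta_*$, $Q_\nu$, $t_\nu$, $\E$, $\Delta_\nu$, and $\varphi_{(t)}$ for the dilated objects, with $\int\varphi_{(t)}=1$. We write $d$ for $d(z/R)$ and leave the numbers $d_\nu$ unchanged. Then
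$$
v_{Q_\nu}\sim d_\nu^{-\mu},\qquad\ell_{Q_\nu}\sim Rd_\nu,\qquad N_{Q_\nu}\sim Rd_\nu^{1-\mu}\to\infty.
$$

We use only the roots with $\nu\ge\nu_0$, where $\nu_0$ is large depending on $R$ and $\eps$, and we put $T:=|t_{\nu_0}|$. Let $J=J_\nu$ be the largest integer with $N_{Q_\nu}(V\lambda)^J\ge2^J$. The $\nu$-th \emph{tree} consists of the generations $0,\dots,J$ of descendants of $Q_\nu$. Its $b^J$ nodes $P$ of generation $J$ are the \emph{leaves}, and they have $N_P\sim2^J$. Put
$$
\Omega:=\Gamma^J,\qquad r=r_\nu:=\frac1{\Omega v_P},\qquad\text{so that}\quad\frac{\ell_P}r=N_P\Omega,\quad\frac{\tau_P}{r^2}=N_P\Omega^2.
$$
The sequence $J_\nu$ is nondecreasing, and $J_\nu=c\nu+O_R(1)$ with $c>0$ independent of $R$. Hence, for some $C_2$ independent of $R$,
\begin{equation}\label{growth}
v_P\le r^{-1}\lesssim_RC_2^J.
\end{equation}
We fix $s_*-s_c>0$ and $\kappa>0$, independently of $R$, so small that
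\begin{equation}\label{exponents}
C_2^{2(s_*-s_c)}<2,\quad C_2^{2\kappa}<2,\quad\kappa<1-\tfrac1\mu,\quad\sum_\nu d_\nu^{(n-a)/2}C_2^{\kappa J_\nu}<\infty.
\end{equation}

\medskip\noindent\emph{Step 2: The incoming waves.}
In this step constants may depend on $R$. Let $h$ be a smooth radial function, compactly supported in the unit cylinder, with $\iint h\ne0$. Set
$$
W(t):=i\int_t^\infty e^{i(t-t')\Delta}h(t')\,dt'.
$$
Then $LW=h$ and $W=0$ for $t\ge1$. For $t\le-1$ we have $W=e^{it\Delta}W_-$, with $W_-$ a nonzero Schwartz function. We normalize $h$ so that
$$
\iint h\cdot W_t=\tfrac12\|\nabla W_-\|_2^2=1.
$$
For a leaf $P$ of the $\nu$-th tree, define
$$
w_P:=\beta\,W\Bigl(\frac{t-t_P}{r^2},\frac xr\Bigr),\qquad\text{where}\quad\beta^2r^{n-2}=b^{-J}\Delta_\nu.
$$
Let $w$ be the sum of $w_P$ over the leaves of all the trees. The function $Lw_P$ is supported in $P^\circ:=\{|t-t_P|<r^2,\ |x|<r\}\subset P$. Thus $w_P$ is a free wave of energy $b^{-J}\Delta_\nu$ that is absorbed in $P^\circ$.

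We first bound the Sobolev norm. Within one tree, the times $t_P$ are separated by at least $\tau_P\ge\Omega^2r^2$. The dispersive estimate gives $|\langle e^{it\Delta}f,f\rangle_{L^2}|\lesssim|t|^{-n/2}$ for $f=W_-$ and $f=\nabla W_-$. Since $n\ge3$, the waves of one tree are almost orthogonal in $L^2$ and in $\dot H^1$. At time $-T$, the squared norms of their sum in these spaces are $O(\Delta_\nu r^2)$ and $O(\Delta_\nu)$. We have $\Delta_\nu\sim A^JE_P$, so interpolation and \eqref{parameters} bound the squared $H^{s_*}$ norm by
$$
\Delta_\nu r^{2-2s_*}\sim A^JN_P^n\,\Omega^{-(2-2s_c)}\,r^{-2(s_*-s_c)}\lesssim2^{-J}r^{-2(s_*-s_c)}.
$$
By \eqref{growth} and \eqref{exponents}, this decays geometrically in $\nu$. Before any fixed negative time, all but finitely many $w_P$ are free waves. Hence $w\in C([-T,0);H^{s_*}_x)$.

Next we show that the other waves are negligible on $P^\circ$:
\begin{equation}\label{cross}
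|\partial_t^i\nabla^l(w-w_P)|\lesssim_{i,l}\Omega^{-n}\beta r^{-2i-l}\qquad\text{on }P^\circ.
\end{equation}
Waves belonging to earlier leaves vanish there. Let $P'$ be a later leaf, with parameters $\beta'$ and $r'\le r$. By the explicit kernel of $e^{it\Delta}$, it contributes at most
$$
C\beta'r'^n\,|t_{P'}-t_P|^{-n/2}\,r^{-2i-l}.
$$
Summing over the tree of $P$ gives $O(\beta r^n\tau_P^{-n/2}r^{-2i-l})$, which is acceptable. For the later trees, observe that
$$
b^J\beta r^n=\frac{\Delta_\nu^{1/2}}{v_{Q_\nu}}\Bigl(\frac{b^{1/2}}{V\Gamma}\Bigr)^Jr^{n/2}
$$
decreases geometrically in $\nu$, because the first factor is a constant multiple of $d_\nu^{(n-a)/2}$. Hence $\sum\beta'r'^n\lesssim b^J\beta r^n$, the sum being over the leaves of all later trees. For these leaves $|t_{P'}-t_P|\ge\tau_{Q_\nu}/2\gtrsim b^J\tau_P$, and \eqref{cross} follows. Since $\sum\beta'r'^n<\infty$, the kernel representation also shows that $w$ is smooth for $t<0$.

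By \eqref{parameters},
\begin{equation}\label{amplitude}
\beta^2v_P^{-4/p}\sim(A/b)^J(N_P\Omega)^n\Omega^{-2}\lesssim2^{-J}\Omega^{-4\bar k}.
\end{equation}
In units $(v_P,1/v_P)$, each derivative costs at most $\Omega^2$. Thus, on $P^\circ$, the function $w$ and its derivatives of order at most $\bar k$ are $O(2^{-J/2})=O(v_P^{-\kappa})$ in these units.

By \eqref{conservation}, $-\D\Theta[w]=\sum_P\mathsf s_P$, where $\mathsf s_P$ is a smooth radial source supported in $P^\circ$. By \eqref{cross}, its three components have sizes $\beta^2r^{-2}$, $\beta^2r^{-3}$, and $\beta^2r^{-4}$, and they vary at the parabolic scale $r$. In the units of $P$, therefore,
\begin{equation}\label{source size}
\|\mathsf s_P\|_{C^{\bar k+1}}\le C(A/b)^J(N_P\Omega^2)^{n+\bar k+2}\le2^{-J}
\end{equation}
for $\nu\ge\nu_0$. Moreover, by \eqref{cross} and the normalization of $h$, as $\nu\to\infty$,
\begin{equation}\label{source integral}
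\iint(\mathsf s_P)_3=(1+o(1))b^{-J}\Delta_\nu,\qquad v_P^2\iint(\mathsf s_P)_1=o(1)b^{-J}\Delta_\nu.
\end{equation}

It remains to bound $w$ pointwise. For every $\sigma\ge0$ we have $|W|\lesssim\langle t\rangle^\sigma(1+|t|+|x|)^{-\frac n2-\sigma}$. Hence
\begin{equation}\label{wP}
|w_P|\lesssim\beta r^{n/2}\min\Bigl\{\Bigl(r+|x|+\frac{|t-t_P|}r\Bigr)^{-n/2},\ r^{-\kappa}|x|^{-\frac n2-\kappa}\Bigr\}.
\end{equation}
If $Q$ has generation $i$, then $r\le v_Q^{-1}b^{-(J-i)}$, and so
\begin{equation}\label{subtree}
\sum_{P\subset Q}\beta r^{n/2}\le b^{-i/2}\Delta_\nu^{1/2}v_Q^{-1}\lesssim2^{-i/2}v_Q^{2/p}\ell_Q^{n/2}.
\end{equation}
For a root, the right-hand side is $\sim d_\nu^{(n-a)/2}$. The second bound in \eqref{wP} and \eqref{exponents} now give $|w|\lesssim|x|^{-\frac n2-\kappa}$.

If $z\notin Q$, then $|x|+|t-t_P|/r\ge\ell_Q/2$ for all leaves $P\subset Q$. By \eqref{subtree}, these leaves contribute $O(2^{-i/2}v_Q^{2/p})$ to $w(z)$. In particular, the roots that do not contain $z$ and have $d_\nu\gtrsim d$ contribute $O(d^{-a/2})$ in total. The roots with $d_\nu\ll d$ do so as well, since for their leaves $|x|+|t-t_P|/r\gtrsim d$. If $z$ lies in a root, we apply the bound to the siblings of the other nodes containing $z$, and we use \eqref{amplitude} for a leaf that contains $z$. The result is
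\begin{equation}\label{w bound}
|w(z)|\lesssim d^{-a/2}+\max_{Q\ni z}v_Q^{2/p},
\end{equation}
where the maximum is zero if no node contains $z$.

\medskip\noindent\emph{Step 3: The state.}
From now on constants are independent of $R$, provided $\nu_0$ is large. We add four kinds of terms to $\Theta_*$.

(A) \emph{Concentration.} For each node $Q$ that is not a leaf, and each child $Q'$ of $Q$, add $\Theta_{\rm b}^{v_Q,\ell_Q}(t-t_{Q'},x)$. These terms have no source. Those belonging to one $Q$ have disjoint supports. By Lemma~\ref{block}, their total contribution to $\M$ is at least
\begin{equation}\label{telescope}
\tfrac34\sum_Q\I_{v_Q}\mathbf 1_Q-\sum_\nu\I_{v_{Q_\nu}}\mathbf 1_{Q_\nu}\ge\tfrac34\sum_Q\I_{v_Q}\mathbf 1_Q-\tfrac14\M(\Theta_*).
\end{equation}

(B) \emph{Passing the sources up the tree.} Fix a nonnegative radial bump in the unit cylinder, and let $\Phi_Q$ be its rescaling to $Q$, normalized so that $\iint\Phi_Q=1$. Let $\mathsf m_Q$ and $\mathsf e_Q$ be the integrals of the first and third components of $\sum_{P\subset Q}\mathsf s_P$. Put $\mathsf t_Q:=(\mathsf m_Q,0,\mathsf e_Q)\Phi_Q$. If $Q$ has generation $i$, then \eqref{source integral} gives
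\begin{equation}\label{totals}
\mathsf e_Q=(1+o(1))b^{-i}\Delta_\nu,\qquad v_Q^2\mathsf m_Q=o(1)b^{-i}\Delta_\nu,
\end{equation}
and $b^{-i}\Delta_\nu\sim(A/b)^iE_Q$.

Consider the source $\mathsf s_Q-\mathsf t_Q$ if $Q$ is a leaf. Otherwise consider $\sum_{Q'}\mathsf t_{Q'}-\mathsf t_Q$, the sum being over the children of $Q$. In the units of $Q$, this source satisfies the hypotheses of Lemma~\ref{divergence}. By \eqref{source size} and \eqref{totals}, its $C^{\bar k+1}$ norm is $O(2^{-i})$. It is therefore the source of a state supported in $Q$ whose $C^{\bar k}$ norm is $O(2^{-i})$.

Fix $i_0$ so large that this state has $\M\ge-\frac14\I_{v_Q}$ whenever $i\ge i_0$, and take $\nu_0$ so large that $J_{\nu_0}>i_0$. Add these states for all nodes of generation at least $i_0$. Their sources telescope to
$$
\sum_P\mathsf s_P-\sum_{Q\in\mathcal G}\mathsf t_Q,
$$
where $\mathcal G$ is the set of all nodes of generation $i_0$.

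(C) \emph{Feeding the collapse.} For $Q\in\mathcal G$ in the $\nu$-th tree, let $\mathsf e_Q^0:=b^{-i_0}\Delta_\nu$, and put $H:=\sum_{Q\in\mathcal G}\mathsf e_Q^0\Phi_Q$. Let $\mathcal A(t)$ be the primitive of $\int H\,dx$ that satisfies $\mathcal A(t_\nu)=\E(t_\nu)$ for all $\nu\ge\nu_0$. Both $\mathcal A$ and $\E$ are nondecreasing, so $|\mathcal A-\E|\le\Delta_\nu$ on $[t_\nu,t_{\nu+1}]$. Add the state with $\rho=j=S=0$ and
$$
e:=(\mathcal A-\E)\varphi_{(t)},\qquad q:=\dv^{-1}\bigl(H-\E'\varphi_{(t)}-e_t\bigr).
$$
The argument of $\dv^{-1}$ has integral zero, so this state is supported in $|x|\le R|t/R|^{1/\gamma}$. Its source is $(0,0,H-\E'\varphi_{(t)})$. By \eqref{window}, it has $\M\ge-\frac14\M(\Theta_*)$. It is discretely self-similar, and hence bounded with all its derivatives in units $(d^{-\mu},Rd)$.

(D) \emph{The discrepancy.} For each $Q\in\mathcal G$, add
$$
(\mathsf m_Q,0,0,\mathsf e_Q-\mathsf e_Q^0,0)\int_{-\infty}^t\Phi_Q\,dt'.
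$$
Its source is $\mathsf t_Q-(0,0,\mathsf e_Q^0\Phi_Q)$. This state is supported where $d\lesssim d_\nu$. By \eqref{totals}, it is $o(1)$ in $C^{\bar k}$ in units $(d_\nu^{-\mu},Rd_\nu)$. Summing a geometric series, we see that the total of these terms is as small as we wish in units $(d^{-\mu},Rd)$ when $\nu_0$ is large. In particular, it has $\M\ge-\frac14\M(\Theta_*)$.

Let $\Theta^\sharp$ be the sum of $\Theta_*$ and the terms (A)--(D). This sum is locally finite away from the origin. Adding the sources and the lower bounds, we find
\begin{equation}\label{sharp}
\D\Theta^\sharp=\sum_P\mathsf s_P=-\D\Theta[w],\qquad\M(\Theta^\sharp)\ge\tfrac14\M(\Theta_*)+\tfrac12\sum_Q\I_{v_Q}\mathbf 1_Q.
\end{equation}

Finally, we truncate in space. For large $\nu_0$, all the added terms and all the sources are supported in $|x|<R/4$. Let $0\le\chi\le1$ be a smooth function of $x/R$ that equals $1$ for $|x|\le R/4$ and vanishes for $|x|\ge R/2$. The commutator $\mathsf c:=\D(\chi\Theta_*)-\chi\D\Theta_*$ is supported in an annulus and is smooth up to $t=0$. It is the source of the state $\Theta^\flat$ with $S=q=0$ and
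$$
j:=\int_0^t\mathsf c_2\,dt',\qquad\rho:=\int_0^t(\mathsf c_1-\dv j)\,dt',\qquad e:=\int_0^t\mathsf c_3\,dt'.
$$
This state is $O(T/R)$, and its derivatives are bounded in units $(1,R)$. We define
$$
\Theta:=\Theta_0+\chi\Theta^\sharp-\Theta^\flat.
$$

\medskip\noindent\emph{Step 4: Verification.}
Claims (i) and (iii) follow from \eqref{sharp}, since $\M(\Theta_0-\Theta^\flat)\ge\frac12\M(\Theta_0)$ when $T/R$ is small.

To prove (ii), suppose first that $z$ lies in some node, and let $Q$ be the smallest one. The terms in (A) and (B) that belong to a node $\tilde Q\supset Q$ are bounded in $C^{\bar k}$ in the units of $\tilde Q$. In the units of $Q$ they are thus $O((v_{\tilde Q}/v_Q)^{4/p})$, which is summable over $\tilde Q$. The remaining terms are bounded in the units of the root. Hence, in the units of $Q$, the state $\Theta$ and its derivatives are bounded at $z$, while $\M(\Theta)\ge\frac12\Id$ by \eqref{sharp}.

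It follows that $v(z)\sim v_Q$, and that in natural units $\Theta(z)$ lies in a fixed compact set of admissible values. In natural units the derivatives are $O(N_Q^{-1})=O(2^{-J})$. By \eqref{growth} and \eqref{exponents}, this is at most $\eps v^{-\kappa}$ when $\nu_0$ is large.

If $z$ lies in no node and $|x|\le R/2$, the same argument applies in units $(d^{-\mu},Rd)$. Now $v\sim d^{-\mu}$, and in natural units the derivatives are
$$
O(R^{-1}d^{\mu-1})=O(R^{-1}v^{-(1-1/\mu)}).
$$
This is at most $\eps v^{-\kappa}$ when $R$ is large. For $|x|\ge R/2$ the state is constant. This proves (ii).

Claim (iv) follows from \eqref{cross} and \eqref{amplitude}, because $v\sim v_P$ on each leaf $P$. The spatial decay in (v) was proved in Step~2, and the bound $|w|\lesssim\rho^{1/2}$ follows from \eqref{w bound}, \eqref{sharp}, and (i). This completes the proof of Proposition~\ref{state}.\qed

\begin{thebibliography}{99}

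\bibitem{B} J. Bourgain, \emph{Scattering in the energy space and below for 3D NLS}, J. Anal. Math. \textbf{75} (1998), 267--297.

\bibitem{CN} T. Cazenave and I. Naumkin, \emph{Local existence, global existence, and scattering for the nonlinear Schr\"odinger equation}, Commun. Contemp. Math. \textbf{19} (2017), 1650038.

\bibitem{CW} T. Cazenave and F. Weissler, \emph{The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. \textbf{14} (1990), 807--836.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. \textbf{57} (2004), 987--1014.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi, \emph{The Euler equations as a differential inclusion}, Ann. of Math. \textbf{170} (2009), 1417--1436.

\bibitem{D} B. Dodson, \emph{Global well-posedness and scattering for nonlinear Schr\"odinger equations with algebraic nonlinearity when $d=2,3$, $u_0$ radial}, arXiv:1405.0218.

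\bibitem{KM} C. Kenig and F. Merle, \emph{Scattering for $\dot H^{1/2}$ bounded solutions to the cubic, defocusing NLS in 3 dimensions}, Trans. Amer. Math. Soc. \textbf{362} (2010), 1937--1962.

\bibitem{MMSZ} Z. Ma, C. Miao, Y. Song, and J. Zheng, \emph{Global well-posedness and scattering for the defocusing nonlinear Schr\"odinger equation below energy space}, arXiv:2609.29840.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, and J. Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. \textbf{227} (2022), 247--413.

\bibitem{Mu} J. Murphy, \emph{Inter-critical NLS: critical $\dot H^s$-bounds imply scattering}, arXiv:1209.4582.

\bibitem{N} J. Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. \textbf{63} (1956), 20--63.

\bibitem{SZ} Q. Su and Z. Zhao, \emph{Global well-posedness and scattering for the three-dimensional defocusing cubic Schr\"odinger equation in $H^s$, $s>\frac12$}, arXiv:2609.24830.

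\bibitem{T} T. Tao, \emph{Finite time blowup for a supercritical defocusing nonlinear Schr\"odinger system}, Anal. PDE \textbf{11} (2018), 383--438.

\bibitem{VZ} M. Visan and X. Zhang, \emph{Global well-posedness and scattering for a class of nonlinear Schr\"odinger equations below the energy space}, Differential Integral Equations \textbf{22} (2009), 99--124.

\bibitem{W} J. Wang, \emph{Global well-posedness and scattering for defocusing nonlinear Schr\"odinger equations on $\R^2$ at almost critical regularity}, arXiv:2612.17276.

\end{thebibliography}

\end{document}
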